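\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\inr}[1]{\langle #1 \rangle}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\def \proof {\noindent {\bf Proof.}\ \ }
\def \endproof {{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}}

\title{Low-Rank Recovery and Phase Retrieval:\\ Explicit Measurements with Stability Guarantees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
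\maketitle

\begin{abstract}
We consider the deterministic design of measurements for low-rank matrix recovery and phase retrieval. It is known that $O(rn)$ random quadratic measurements allow every $n\times n$ Hermitian matrix of rank $r$ to be recovered by convex programming, with error constants that do not depend on $n$. The known deterministic designs of comparable size have no such stability guarantee. We construct, in deterministic polynomial time and for every $r\leq n$, a family of $rn\,2^{O((\log\log n)^4)}=rn^{1+o(1)}$ quadratic measurements that does. The guarantee holds for all real or complex matrices simultaneously, and it tolerates arbitrary noise and approximately low rank. In the nuclear norm the error bound has absolute constants. In the Frobenius norm the noise is amplified by at most $O(\log 2r)$. In particular, PhaseLift stably recovers every vector from $n^{1+o(1)}$ explicit intensity measurements. We also obtain explicit measurements with $rn^{1+o(1)}$ outcomes for the tomography of quantum states of rank $r$, and explicit sections of the nuclear norm ball that nearly attain its Gelfand widths. The number of measurements is optimal up to the factor $n^{o(1)}$. Removing this factor, even for $r=1$, would give explicit Euclidean sections of $\ell_1^N$ of proportional dimension.
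\end{abstract}

\section{Introduction}
Many problems in imaging and in quantum tomography call for the recovery of an $n\times n$ Hermitian matrix $X$ of low rank from the quadratic measurements
\begin{equation}\label{eq:meas}
y_k=\inr{a_k,Xa_k}+w_k,\quad k=1,\ldots,N,
\end{equation}
where the vectors $a_k$ are known and $w_k$ is noise. When $X=xx^*$ one observes the intensities $|\inr{a_k,x}|^2$, and the problem is that of {\em phase retrieval}.

The theory for random measurements is well developed. Following \cite{RFP,CSV}, it was shown that $O(n)$ Gaussian vectors suffice for stable phase retrieval \cite{EM}, that the convex program PhaseLift attains this rate \cite{CL,DH}, and that $O(rn)$ vectors suffice for matrices of rank $r$ \cite{CZ,CCG,KRT,KKRT}. Much effort has gone into reducing the randomness, by sampling from spherical designs \cite{GKK,KRT}, from Pauli operators \cite{Liu}, or from diffraction masks, for which the optimal sampling rate was obtained recently \cite{HL}. All of these ensembles are still random, and no efficient way is known to verify that a given draw is good.

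Deterministic designs with $O(rn)$ measurements do exist. Forbes and Shpilka \cite{FS} gave one with an algebraic decoder for exact data, and Kech \cite{Kech} gave one for which a convex program succeeds; see also \cite{BH} for phase retrieval. However, no stability bound that is independent of the dimension is known for these designs. Sampling entries along an expander \cite{HSS,BJ} is deterministic and robust, but it applies only to incoherent matrices. The difficulty of writing down a stable ensemble is pointed out, already for phase retrieval, in \cite[Section 4]{FG}. This leaves the following question.

\begin{Question}\label{qu:main}
Is there an explicit family of about $rn$ measurements from which every matrix of rank $r$ can be recovered efficiently, with stability constants that do not depend on $n$?
\end{Question}

The corresponding question for sparse vectors is notoriously open: the known explicit matrices with the restricted isometry property have a number of rows that is nearly quadratic in the sparsity \cite{BDFKK}. Here we show that for matrices the answer is affirmative, with $N=rn^{1+o(1)}$ for every $r$. To the best of our knowledge, no deterministic family of $o(n^2)$ measurements was known to give such a recovery guarantee, even when $r=1$. We do not reach $N=O(rn)$, and Section~\ref{sec:sections} explains the obstacle.

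The starting point is the approach of Eldar and Mendelson \cite{EM}. They write a difference of two quadratic measurements as a product,
\begin{equation}\label{eq:product}
\inr{a,s}^2-\inr{a,t}^2=\inr{a,s-t}\inr{a,s+t},
\end{equation}
and so reduce stability to a lower bound on the mean absolute value of a product of two linear forms. That bound follows from a small-ball estimate for each factor separately, and randomness transfers it to the sample. It turns out that both steps have deterministic substitutes. We replace the small-ball estimate by a family of linear maps, most of which act almost isometrically on any given subspace of dimension $r$. We then pair these maps along an expander, which makes the two factors of the product nearly independent.

The family of maps is built by the method that Indyk \cite{Ind} introduced for embedding $\ell_2$ in $\ell_1$, which alternates uncertainty principles with extractors. Fawzi, Hayden and Sen \cite{FHS} recast this method in the language of quantum information. Their results treat a single vector, or a pair of vectors, and we believe that the stability inequality for two vectors (Corollary~\ref{cor:pr}) could also be extracted from their identification codes. The property we need in rank $r$ is a form of the quantum-to-classical extraction of Berta, Fawzi and Wehner \cite{BFW}, with a short seed. We obtain it from an uncertainty principle for matrices and from the extractor of \cite{Tre,DPVR}. Pairing measurement vectors along an expander goes back to \cite{ABFM}, where the vectors themselves are random. What is new here is the linear dependence on $r$, and an inequality that holds for matrices of every rank, as convex recovery requires.

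Section~\ref{sec:main} states the main results. Section~\ref{sec:stab} contains the construction and the proof of stability, and Section~\ref{sec:noise} treats recovery from noisy data. Section~\ref{sec:sections} relates the problem to Euclidean sections of $\ell_1$.

We use the following notation. The field $\K$ is $\R$ or $\C$, and $\inr{u,v}=u^*v$. The singular values of $Z$ are $\sigma_1(Z)\geq\sigma_2(Z)\geq\cdots$, and $\|Z\|_{S_1}$, $\|Z\|_{S_2}$ are its nuclear and Frobenius norms. We put
$$
\|Z\|_{(r)}=\sum_{l\leq r}\sigma_l(Z),\qquad \tau_r(Z)=\sum_{l>r}\sigma_l(Z).
$$
The symbol $\E$ denotes an average, which is over a finite set unless stated otherwise. Logarithms are to base $2$, and $\ell=\log\log(4n)$. The letter $C$ denotes absolute constants whose value may change from line to line.

\section{Problem Formulation and Main Results}\label{sec:main}

For a family $\A=(a_k)_{k=1}^N$ in $\K^n$ and a Hermitian matrix $Z\in\K^{n\times n}$, set
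$$
\A(Z)=\left(\inr{a_k,Za_k}\right)_{k=1}^N,\qquad \|Z\|_{\A}=\frac1N\|\A(Z)\|_1 .
$$
The data \eqref{eq:meas} is then $y=\A(X)+w$.

\subsection{Assumptions on $X$ and $a$}
We assume only that $X$ is Hermitian. Its distance from the matrices of rank $r$ enters the results through $\tau_r(X)$. Both $X$ and the noise may depend on $\A$.

A stability constant is meaningful only once the scale of the measurements is fixed.
\begin{Definition}
The family $\A$ is isotropic if $N^{-1}\sum_{k=1}^N a_ka_k^*=I_n$.
\end{Definition}
By the spectral theorem, an isotropic family satisfies
\begin{equation}\label{eq:iso}
|\tr Z|\leq\|Z\|_{\A}\leq\|Z\|_{S_1}.
\end{equation}
We call a construction {\em explicit} if a deterministic algorithm outputs it in time polynomial in $n$. The coordinates of our vectors are Gaussian integers multiplied by powers of $\sqrt2$, so they can be listed exactly. Repetitions are allowed in every family.

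\subsection{Stability Results}
The main result is the following.
\begin{Theorem}\label{thm:main}
There is an absolute constant $C$ for which the following holds. For every $1\leq r\leq n$ there is an explicit isotropic family $\A$ of
\begin{equation}\label{eq:N}
N\leq rn\,2^{C(\log\log 4n)^4}
\end{equation}
vectors in $\K^n$ such that every Hermitian $Z\in\K^{n\times n}$ satisfies
\begin{align}
\|Z\|_{(r)}&\leq\tfrac14\|Z\|_{S_1}+32\sqrt r\,\|Z\|_{\A},\label{eq:nsp1}\\
\|Z\|_{S_2}&\leq r^{-1/2}\|Z\|_{S_1}+32\log(2r)\,\|Z\|_{\A}.\label{eq:nsp2}
\end{align}
\end{Theorem}
These are robust null space properties, similar to those established for random ensembles in \cite{KKRT}.

The bound \eqref{eq:N} is optimal up to the factor $n^{o(1)}$. Indeed, by \eqref{eq:nsp1}, no nonzero matrix of rank at most $2r$ lies in the kernel of $\A$. The real symmetric matrices supported on the union of the first $r$ rows and the first $r$ columns have rank at most $2r$, and they form a space of dimension at least $rn/2$. Hence $N\geq rn/2$.

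The factor $\sqrt r$ in \eqref{eq:nsp1} cannot be improved for any isotropic family. Let $Z=\sum_{l\leq r}\pm u_lu_l^*$, with independent random signs and a uniformly random orthonormal system $(u_l)$. Then $\|Z\|_{(r)}=\|Z\|_{S_1}=r$. On the other hand, the expectation of $|\inr{a,Za}|^2$ is at most $3r\|a\|_2^4/n^2$, so that of $\|Z\|_{\A}$ is at most $\sqrt{3r}$.

When $r=1$ we obtain stability in the sense of \cite{EM}.
\begin{Corollary}\label{cor:pr}
There is an explicit isotropic family of $N=n^{1+o(1)}$ vectors in $\R^n$ such that for all $s,t\in\R^n$,
$$
\frac{1}{128}\|s-t\|_2\|s+t\|_2\leq\frac1N\sum_{k=1}^N\left|\inr{a_k,s}^2-\inr{a_k,t}^2\right|\leq\|s-t\|_2\|s+t\|_2 .
$$
\end{Corollary}
The complex version appears in Section~\ref{sec:examples}.

\subsection{Noisy Recovery Results}
Suppose that $N^{-1}\|w\|_1\leq\eta$. We consider nuclear norm minimization over Hermitian matrices,
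\begin{equation}\label{eq:P1}
\min\ \|Y\|_{S_1}\quad\text{subject to}\quad N^{-1}\|\A(Y)-y\|_1\leq\eta .
\end{equation}
If $X$ is positive semidefinite, one may instead solve
\begin{equation}\label{eq:P2}
\min\ \|\A(Y)-y\|_1\quad\text{subject to}\quad Y\succeq0,
\end{equation}
which is the form of PhaseLift studied in \cite{CL} and requires no knowledge of $\eta$. Both are semidefinite programs.
\begin{Theorem}\label{thm:noisy}
Let $\A$ be the family from Theorem~\ref{thm:main}, and let $y=\A(X)+w$ with $N^{-1}\|w\|_1\leq\eta$. Let $\hat X$ be a solution of \eqref{eq:P1} or, if $X\succeq0$, of \eqref{eq:P2}. Then
\begin{align*}
\|\hat X-X\|_{S_1}&\leq4\tau_r(X)+260\sqrt r\,\eta,\\
\|\hat X-X\|_{S_2}&\leq4\tau_r(X)/\sqrt r+324\log(2r)\,\eta .
\end{align*}
\end{Theorem}
In particular, every matrix of rank at most $r$ is recovered exactly from noise-free data. We do not know whether the factor $\log(2r)$ is needed for our construction.

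\subsection{Technical Tool}
The role of the small-ball estimate is played by the following notion.
\begin{Definition}\label{def:dec}
A finite family $(E_i)_{i\in I}$ of real $b\times n$ matrices is an $(r,\eps)$-decoupler if $\E_iE_i^TE_i=I_n$ and, for every $U\in\C^{n\times r}$,
\begin{equation}\label{eq:dec}
\E_i\left\|(E_iU)^*(E_iU)-U^*U\right\|_{S_1}\leq\eps\|U\|_{S_2}^2 .
\end{equation}
Its block size is $b$, and its redundancy is $|I|b/n$.
\end{Definition}
Thus a typical $E_i$ nearly preserves the inner products between any $r$ given vectors.
\begin{Theorem}\label{thm:dec}
Let $n\geq2$ be a power of $2$ and let $1\leq r\leq n$. There is an explicit $(r,1/144)$-decoupler with block size $2\leq b\leq\min\{n,r2^{C\ell}\}$ and redundancy at most $2^{C\ell^4}$. Both $b$ and $|I|$ are powers of $2$.
\end{Theorem}

\section{Stability Results}\label{sec:stab}
We first deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:dec}, then prove Theorem~\ref{thm:dec}, and end with examples.

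\subsection{Preliminaries: Bases and Expanders}
Let $m\geq2$ be a power of $2$, let $\F_m$ be the field with $m$ elements, and put $\chi(x)=(-1)^{{\rm Tr}\,x}$. For $\alpha\in\F_m$ define an orthogonal $m\times m$ matrix by
$$
H_\alpha(\beta,x)=m^{-1/2}\chi(\alpha x^3+\beta x),\qquad\beta,x\in\F_m .
$$
The following properties of these dual BCH vectors are standard.
\begin{Lemma}\label{lem:bases}
If $\alpha\neq\alpha'$, the entries of $H_\alpha H_{\alpha'}^T$ have modulus at most $2/\sqrt m$. Moreover, if $\xi$ ranges over the $m^2$ rows of the matrices $\sqrt mH_\alpha$, then $\E\xi\xi^T=I_m$ and $\E|\inr{\xi,v}|\geq\|v\|_2/\sqrt3$ for every $v\in\C^m$.
\end{Lemma}
\proof
For $\alpha\neq0$,
$$
\Big(\sum_x\chi(\alpha x^3+\beta x)\Big)^2=\sum_u\chi(\alpha u^3+\beta u)\sum_x\chi\left(x^2(\alpha u+\alpha^2u^4)\right)\leq4m,
$$
since the inner sum vanishes unless $\alpha u+\alpha^2u^4=0$. This gives the first claim. The identity $\E\xi\xi^T=I_m$ follows from orthogonality.

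Next, suppose that $\sum_{j\leq4}x_j=\sum_{j\leq4}x_j^3=0$. If $x_1=x_2$ then $x_3=x_4$. Otherwise the pairs $\{x_1,x_2\}$ and $\{x_3,x_4\}$ have the same sum and the same product, and so they coincide. Hence $\E|\inr{\xi,v}|^4\leq3\|v\|_2^4$, and the last claim follows from H\"older's inequality.
\endproof

We use the expanders that come from small-bias sets.
\begin{Theorem}\label{thm:bias}\cite{AGHP}
Let $I=\F_2^t$ and $0<\lambda<1$. One can construct, deterministically and in time polynomial in $t/\lambda$, a multiset $S$ in $I$ such that $|\E_{s\in S}(-1)^{u\cdot s}|\leq\lambda$ for every $u\neq0$. Its cardinality is a power of $2$ and is at most $C(t+1)^2/\lambda^2$.
\end{Theorem}
By Parseval's identity, any functions $f,h:I\to\C^k$ then satisfy
\begin{equation}\label{eq:mix}
\left|\E_{i\in I,\,s\in S}\inr{h(i+s),f(i)}-\inr{\E h,\E f}\right|\leq\lambda\left(\E\|f\|_2^2\right)^{1/2}\left(\E\|h\|_2^2\right)^{1/2}.
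\end{equation}
We also need the Powers--St{\o}rmer inequality \cite{PS}: if $P,Q\succeq0$, then
\begin{equation}\label{eq:PS}
\|P^{1/2}-Q^{1/2}\|_{S_2}^2\leq\|P-Q\|_{S_1}.
\end{equation}

\subsection{Proof of Theorem~\ref{thm:main}}
We may assume that $n\geq2$ is a power of $2$. Otherwise, pad $Z$ with zeros and delete the extra coordinates of the vectors $a_k$.

The central step is a lower bound on an average of products. It applies to matrices of arbitrary rank.
\begin{Proposition}\label{prop:product}
Let $(E_i)_{i\in I}$ be a $(k,1/144)$-decoupler with $k\leq n$ and $I=\F_2^t$, and let $S$ be as in Theorem~\ref{thm:bias}. Then every Hermitian $Z$ satisfies
$$
\|Z\|_{(k)}\leq2\lambda\|Z\|_{S_1}+2\sqrt k\;\E_{i,s}\|E_iZE_{i+s}^T\|_{S_2}.
$$
\end{Proposition}
\proof
Write $Z=\sum_{l=1}^n\zeta_lu_lu_l^*$, with $(u_l)$ orthonormal and $|\zeta_1|\geq\cdots\geq|\zeta_n|$. Let $U$ have the columns $|\zeta_l|^{1/2}u_l$ for $l\leq k$, so that $\|U\|_{S_2}^2=\|Z\|_{(k)}$. Let $D$ be the $k\times k$ diagonal matrix of the signs of $\zeta_1,\ldots,\zeta_k$, where zero has the sign $+1$.

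Take the polar decomposition $E_iU=V_i|E_iU|$, in which the $b\times k$ matrix $V_i$ has operator norm at most $1$. By \eqref{eq:PS} and \eqref{eq:dec},
$$
\E_i\big\|E_iU-V_i|U|\big\|_{S_2}^2\leq\E_i\big\||E_iU|-|U|\big\|_{S_2}^2\leq\|Z\|_{(k)}/144 .
$$
Put $\delta_l=(\E_i\|E_iu_l-V_ie_l\|_2^2)^{1/2}$ for $l\leq k$. Since $|U|$ is diagonal, the left-hand side above equals $\sum_{l\leq k}|\zeta_l|\delta_l^2$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:delta}
\sum_{l\leq k}|\zeta_l|\delta_l\leq\|Z\|_{(k)}/12 .
\end{equation}

Consider
$$
\Gamma=\E_{i,s}\tr\left(DV_i^*E_iZE_{i+s}^TV_{i+s}\right).
$$
Since $\|V_{i+s}DV_i^*\|_{S_2}\leq\sqrt k$,
\begin{equation}\label{eq:Gup}
|\Gamma|\leq\sqrt k\;\E_{i,s}\|E_iZE_{i+s}^T\|_{S_2}.
\end{equation}
To bound $\Gamma$ from below, set $f_l(i)=V_i^*E_iu_l$ and $m_l=\E_if_l(i)$ for $1\leq l\leq n$. Then $\E_i\|f_l(i)\|_2^2\leq1$ and
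$$
\Gamma=\sum_{l=1}^n\zeta_l\,\E_{i,s}\inr{f_l(i+s),Df_l(i)}.
$$
Applying \eqref{eq:mix} to each term,
\begin{equation}\label{eq:Gmix}
\Big|\Gamma-\sum_{l=1}^n\zeta_l\inr{m_l,Dm_l}\Big|\leq\lambda\|Z\|_{S_1}.
\end{equation}

Observe that $m_l=Mu_l$ for the $k\times n$ matrix $M=\E_iV_i^*E_i$, which has operator norm at most $1$. Hence $\|m_l\|_2\leq1$ and $\sum_{l=1}^n\|m_l\|_2^2=\|M\|_{S_2}^2\leq k$. For $l\leq k$, let $t_l=|\inr{e_l,m_l}|$. Because
$$
\inr{e_l,m_l}=\E_i\inr{V_ie_l,E_iu_l}=1-\E_i\inr{E_iu_l-V_ie_l,E_iu_l},
$$
we have $1-\delta_l\leq t_l\leq1$. For $l\leq k$,
$$
\zeta_l\inr{m_l,Dm_l}\geq|\zeta_l|\left(2t_l^2-\|m_l\|_2^2\right)\geq|\zeta_l|(2t_l^2-1).
$$
The remaining terms satisfy
$$
\sum_{l>k}|\zeta_l|\,\|m_l\|_2^2\leq|\zeta_k|\sum_{l\leq k}(1-t_l^2)\leq\sum_{l\leq k}|\zeta_l|(1-t_l^2).
$$
Using $1-t_l^2\leq2\delta_l$ and \eqref{eq:delta}, we conclude that
$$
\sum_{l=1}^n\zeta_l\inr{m_l,Dm_l}\geq\sum_{l\leq k}|\zeta_l|\left(1-3(1-t_l^2)\right)\geq\frac12\|Z\|_{(k)}.
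$$
Together with \eqref{eq:Gup} and \eqref{eq:Gmix}, this proves the claim.
\endproof

Next, we read off the Frobenius norm of a block from scalar products. The tensoring argument is the one used in \cite{IS}.
\begin{Lemma}\label{lem:inner}
Let $2\leq b\leq n$ be a power of $2$. There is an explicit family $G$ in $\R^b$, whose cardinality is a power of $2$ and at most $b2^{C\ell^4}$, such that $\E_{g\in G}\,gg^T=I_b$ and
$$
\E_{g,h\in G}|g^TYh|\geq\tfrac14\|Y\|_{S_2}\quad\text{for every }Y\in\C^{b\times b}.
$$
\end{Lemma}
\proof
Let $(F_j)$ be the $(1,1/144)$-decoupler on $\R^b$ from Theorem~\ref{thm:dec}. Its block size is $b_1\leq2^{C\ell}$. Let $G$ consist of the vectors $F_j^T\xi$, where $\xi$ is as in Lemma~\ref{lem:bases} with $m=b_1$. This family is isotropic and has the stated cardinality.

For a unit vector $v\in\C^b$, \eqref{eq:dec} gives
$$
\E_j\|F_jv\|_2\geq\E_j\min\{\|F_jv\|_2^2,1\}\geq143/144 .
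$$
By Lemma~\ref{lem:bases}, $\E_g|g^Tv|\geq\frac12\|v\|_2$ for all $v\in\C^b$. We use this twice, with Jensen's inequality in between:
$$
\E_{g,h}|g^TYh|\geq\frac12\E_g\|Y^Tg\|_2\geq\frac12\Big(\sum_l\left(\E_g|g^TYe_l|\right)^2\Big)^{1/2}\geq\frac14\|Y\|_{S_2}.
$$
\endproof

We now turn products into quadratic measurements, by reading \eqref{eq:product} from right to left.
\begin{Proposition}\label{prop:family}
Let $1\leq k\leq n$ and $0<\lambda<1$. One can construct, deterministically and in time polynomial in $n/\lambda$, an isotropic family $\A_{k,\lambda}$ in $\K^n$ such that every Hermitian $Z$ satisfies
$$
\|Z\|_{(k)}\leq2\lambda\|Z\|_{S_1}+16\sqrt k\,\|Z\|_{\A_{k,\lambda}}.
$$
Its cardinality is a power of $2$ and is at most $kn\lambda^{-2}2^{C\ell^4}$.
\end{Proposition}
\proof
Take the $(k,1/144)$-decoupler $(E_i)_{i\in I}$ from Theorem~\ref{thm:dec}, and identify $I$ with $\F_2^t$. Let $S$ and $G$ be given by Theorem~\ref{thm:bias} and Lemma~\ref{lem:inner}. Put $\Omega=\{\pm1\}$ if $\K=\R$, and $\Omega=\{\pm1,\pm\sqrt{-1}\}$ if $\K=\C$. The family consists of the vectors
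$$
a=\frac{1}{\sqrt2}\left(E_i^Tg+\omega E_{i+s}^Th\right),\qquad i\in I,\ s\in S,\ g,h\in G,\ \omega\in\Omega .
$$
Averaging over $\omega$ removes the cross terms in $aa^*$, so the family is isotropic. Its cardinality is at most $4|I||S||G|^2$. The stated bound follows because $|I|b\leq n2^{C\ell^4}$, $b\leq k2^{C\ell}$, $|G|\leq b2^{C\ell^4}$ and $|S|\leq\lambda^{-2}2^{C\ell}$.

Fix $i,s,g,h$ and let $\zeta=g^TE_iZE_{i+s}^Th$. Then $\inr{a,Za}=c+{\rm Re}(\omega\zeta)$, where $c$ does not depend on $\omega$. Pairing $\omega$ with $-\omega$, and noting that $\zeta$ is real when $\K=\R$,
$$
\E_\omega|\inr{a,Za}|\geq\E_\omega|{\rm Re}(\omega\zeta)|\geq|\zeta|/2 .
$$
By Lemma~\ref{lem:inner}, $\|Z\|_{\A_{k,\lambda}}\geq\frac18\E_{i,s}\|E_iZE_{i+s}^T\|_{S_2}$. Now apply Proposition~\ref{prop:product}.
\endproof

To complete the proof of Theorem~\ref{thm:main}, let $J=\lfloor\log r\rfloor+1$ and let $k$ range over the $J$ values $1,2,4,\ldots,2^{J-1}$. Set
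$$
\A_0=\A_{r,1/8},\qquad\A_k=\A_{k,\lambda_k},\qquad\lambda_k=\frac{1}{4J}\sqrt{\frac kr}.
$$
The cardinalities of these families are powers of $2$, so repeating vectors brings them all to a common size, which is at most $rn2^{C\ell^4}$. Let $\A$ consist of $J$ copies of $\A_0$ and one copy of each $\A_k$. It is isotropic, it satisfies \eqref{eq:N}, and
$$
\|Z\|_{\A}=\frac12\|Z\|_{\A_0}+\frac1{2J}\sum_k\|Z\|_{\A_k}.
$$
Inequality \eqref{eq:nsp1} is now Proposition~\ref{prop:family} for $\A_0$.

For \eqref{eq:nsp2}, split the leading singular values into the groups $k\leq l<2k$, which cover $1\leq l\leq r$. The Euclidean norm of such a group is at most $\sqrt k\,\sigma_k(Z)\leq\|Z\|_{(k)}/\sqrt k$. Therefore,
$$
\Big(\sum_{l\leq r}\sigma_l^2(Z)\Big)^{1/2}\leq\sum_k\Big(\frac{2\lambda_k}{\sqrt k}\|Z\|_{S_1}+16\|Z\|_{\A_k}\Big)\leq\frac{\|Z\|_{S_1}}{2\sqrt r}+32J\|Z\|_{\A}.
$$
Finally, $\sum_{l>r}\sigma_l^2(Z)\leq\|Z\|_{(r)}\tau_r(Z)/r\leq\|Z\|_{S_1}^2/(4r)$, and $J\leq\log(2r)$. This proves \eqref{eq:nsp2}.
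\endproof

\subsection{Constructing Decouplers}
We reduce the block size in steps. Each step takes the dimension from $m$ to at most $r(m/r)^{7/8}$.

\subsubsection{An Uncertainty Principle for Matrices}
Applying the usual uncertainty principle to the rows of an $m\times r$ matrix is useful only when $r<\sqrt m$, and it would lead to a block size of order $r^2$. The next lemma involves only the ratio $r/m$, apart from a logarithm. This is the reason that $N$ is linear in $r$.
\begin{Lemma}\label{lem:unc}
Let $m$ be a power of $2$, fix a set of $T\geq2$ values of $\alpha\in\F_m$, and put $\Lambda=\lceil\log(rT)\rceil$. Let $U\in\C^{m\times r}$ have orthogonal columns and $\|U\|_{S_2}=1$. There are matrices $V_\alpha$, obtained from $H_\alpha U$ by replacing some entries by zero, such that
$$
\E_\alpha\|H_\alpha U-V_\alpha\|_{S_2}^2\leq5/T,
$$
and every row $v$ of every $V_\alpha$ satisfies
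$$
v^*v\preceq2\Lambda T^2\sqrt{r/m}\;U^*U .
$$
\end{Lemma}
\proof
Put $\theta=2T^2\sqrt{r/m}$. First, consider an $m\times q$ matrix $W$ with orthonormal columns, where $1\leq q\leq r$. Call a row of $H_\alpha W$ heavy if its squared norm exceeds $\theta$. There are at most $q/\theta$ heavy rows. Let $P_\alpha$ be the coordinate projection onto them, and set
$$
B_\alpha=H_\alpha^TP_\alpha H_\alpha W,\qquad\gamma=\sum_\alpha\|B_\alpha\|_{S_2}^2 .
$$
We claim that $\gamma\leq2q$.

For $\alpha\neq\alpha'$, the quantity $\tr(B_\alpha^*B_{\alpha'})$ is a sum over pairs of heavy rows. Each term is an entry of $H_\alpha H_{\alpha'}^T$ times the inner product of the two rows. Over all pairs of rows, the squared moduli of these inner products sum to $\|H_\alpha WW^*H_{\alpha'}^T\|_{S_2}^2=q$. By Lemma~\ref{lem:bases} and the Cauchy--Schwarz inequality,
$$
|\tr(B_\alpha^*B_{\alpha'})|\leq\frac{2}{\sqrt m}\cdot\frac q\theta\cdot\sqrt q\leq\frac{q}{T^2}.
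$$
Hence $\|\sum_\alpha B_\alpha\|_{S_2}^2\leq\gamma+q$. Since $\gamma=\tr(W^*\sum_\alpha B_\alpha)$, it follows that $\gamma^2\leq q(\gamma+q)$, which proves the claim.

Now let $s_1,\ldots,s_r$ be the norms of the columns of $U$. For $0\leq j<\Lambda$, group together the columns with $2^{-j-1}<s_l^2\leq2^{-j}$. The remaining columns have total squared norm at most $r2^{-\Lambda}\leq1/T$, and we set them to zero in every $V_\alpha$.

For each nonempty group, let $W$ consist of its normalized columns. Within the columns of that group, set to zero the rows that are heavy in $H_\alpha W$. On average over $\alpha$ this removes a squared norm of at most $2^{-j}\cdot2q/T$, which is at most $4/T$ times the squared norm of the group. The first assertion follows.

A row of $V_\alpha$ has the form $v=z\,{\rm diag}(s_l)$, where each group contributes at most $\theta$ to $\|z\|_2^2$. Thus $v^*v\preceq\Lambda\theta\,{\rm diag}(s_l^2)=\Lambda\theta\,U^*U$.
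\endproof

\subsubsection{Reducing the Block Size}
The conclusion of Lemma~\ref{lem:unc} is a bound on the conditional min-entropy of the row index. De, Portmann, Vidick and Renner showed that Trevisan's extractor works under exactly this type of assumption. We state their result in matrix form, and with weaker parameters than they obtain.
\begin{Theorem}\label{thm:ext}\cite[Section 5]{DPVR}
There is an absolute constant $c_1$ for which the following holds. For integers $1\leq\mu\leq\nu$ and for $0<\delta\leq1/4$, there are $d\leq c_1\log^3(\nu/\delta)$ and a map
$$
{\rm Ext}:\{0,1\}^\nu\times\{0,1\}^d\to\{0,1\}^\mu,
$$
computable in time polynomial in $\nu/\delta$, with the following property. Let $(\rho_x)_{x\in\{0,1\}^\nu}$ and $\rho$ be positive semidefinite matrices with $\sum_x\tr\rho_x=\tr\rho=1$. If $\rho_x\preceq2^{-\kappa}\rho$ for all $x$, where $\kappa\geq2\mu+c_1\log(\nu/\delta)$, then
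$$
\E_{p\in\{0,1\}^d}\sum_{z\in\{0,1\}^\mu}\Big\|\sum_{x:\,{\rm Ext}(x,p)=z}\rho_x-2^{-\mu}\sum_x\rho_x\Big\|_{S_1}\leq2\delta .
$$
\end{Theorem}

\begin{Lemma}\label{lem:step}
There is an absolute constant $c_2$ for which the following holds. Let $m$ and $L$ be powers of $2$ with $L\geq\max\{4,\log(4m)\}$ and $m/r\geq L^{c_2}$. There is an explicit $(r,50/L)$-decoupler on $\R^m$ whose redundancy is at most $2^{C\log^3L}$ and whose block size satisfies $L\leq b\leq r(m/r)^{7/8}$. The block size and the number of blocks are powers of $2$.
\end{Lemma}
\proof
Put
$$
\nu=\log m,\qquad\mu=\lfloor\tfrac15\log(m/r)\rfloor,\qquad T=L^2,\qquad b=Lm2^{-\mu}.
$$
If $c_2$ is large enough, then $T\leq m$, $\mu\geq1$, and $b$ satisfies the stated bounds. Fix $T$ values of $\alpha$, identify $\F_m$ with $\{0,1\}^\nu$, and take ${\rm Ext}$ from Theorem~\ref{thm:ext} with $\delta=1/L$.

The fibers of ${\rm Ext}(\cdot,p)$ need not have equal sizes. Call $z$ crowded if its fiber has more than $b$ points. At most $2^\mu/L$ values are crowded. Reassign the points of the crowded fibers greedily, so as to obtain a map $f_p$ all of whose fibers have at most $b$ points. This is possible because $2^\mu b\geq m$.

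Let $E_{\alpha,p,z}$ consist of the rows of $2^{\mu/2}H_\alpha$ indexed by $f_p^{-1}(z)$, padded with zero rows to height $b$. For fixed $\alpha$ and $p$ we have $\E_zE_{\alpha,p,z}^TE_{\alpha,p,z}=I_m$. The redundancy is $T2^dL\leq2^{C\log^3L}$, since $\nu\leq L$.

It remains to verify \eqref{eq:dec}. That inequality is homogeneous, and it is unchanged when $U$ is multiplied on the right by a unitary matrix. We may therefore assume that $U$ is as in Lemma~\ref{lem:unc}. Fix $\alpha$, let $u_x$ and $v_x$ be the rows of $H_\alpha U$ and $V_\alpha$, and put $\eta_\alpha=\|H_\alpha U-V_\alpha\|_{S_2}\leq1$. For a map $f:\{0,1\}^\nu\to\{0,1\}^\mu$, let
$$
\Delta_\alpha(f)=\sum_z\Big\|\sum_{x:\,f(x)=z}u_x^*u_x-2^{-\mu}U^*U\Big\|_{S_1}.
$$
The left-hand side of \eqref{eq:dec} equals $\E_{\alpha,p}\Delta_\alpha(f_p)$.

Define $\rho_x=v_x^*v_x+m^{-1}\eta_\alpha^2\,U^*U$. Since $\|V_\alpha\|_{S_2}^2=1-\eta_\alpha^2$, the traces of these matrices sum to $1$. Since $\Lambda\leq3L$, Lemma~\ref{lem:unc} gives
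$$
\rho_x\preceq7L^5\sqrt{r/m}\;U^*U .
$$
The hypothesis of Theorem~\ref{thm:ext} thus holds with $\kappa=\frac12\log(m/r)-\log(7L^5)$, provided that $c_2$ is large enough. Also,
$$
\sum_x\|\rho_x-u_x^*u_x\|_{S_1}\leq\sum_x\|u_x-v_x\|_2\left(\|u_x\|_2+\|v_x\|_2\right)+\eta_\alpha^2\leq3\eta_\alpha .
$$
We replace $\rho_x$ by $u_x^*u_x$ in both sums in Theorem~\ref{thm:ext} and average over $\alpha$, which gives
$$
\E_{\alpha,p}\Delta_\alpha({\rm Ext}(\cdot,p))\leq\frac2L+6\sqrt{\frac5T}\leq\frac{16}{L}.
$$

Finally, taking traces shows that the sum of $\|u_x\|_2^2$ over the crowded fibers is at most $1/L+\Delta_\alpha({\rm Ext}(\cdot,p))$. Reassigning these points changes $\Delta_\alpha$ by at most twice that amount. Hence $\E_{\alpha,p}\Delta_\alpha(f_p)\leq3\cdot16/L+2/L=50/L$.
\endproof

\subsubsection{Proof of Theorem~\ref{thm:dec}}
Decouplers can be composed. Let $(E_i)$ be an $(r,\eps)$-decoupler with block size $b$, and let $(E'_j)$ be an $(r,\eps')$-decoupler on $\R^b$. Apply \eqref{eq:dec} for $(E'_j)$ to each matrix $E_iU$, and recall that $\E_i\|E_iU\|_{S_2}^2=\|U\|_{S_2}^2$. By the triangle inequality, $(E'_jE_i)_{i,j}$ is an $(r,\eps+\eps')$-decoupler. Its redundancy is the product of the two redundancies.

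Let $L$ be the smallest power of $2$ with $L\geq7200\log(4n)$, so that $\log L\leq C\ell$. Start from the family consisting of $I_n$ alone. As long as the current block size $m$ satisfies $m/r\geq L^{c_2}$, compose with the decoupler of Lemma~\ref{lem:step}.

Each step at least halves the block size. There are thus at most $\log n$ steps, and the total error is at most $50\log n/L\leq1/144$. Each step also multiplies $\log(m/r)$ by at most $7/8$. There are thus at most $C\ell$ steps, and the total redundancy is at most $2^{C\ell\log^3L}\leq2^{C\ell^4}$. The final block size is less than $rL^{c_2}\leq r2^{C\ell}$. All the matrices involved have size polynomial in $n$, and so the construction is explicit.
\endproof

\subsection{Examples}\label{sec:examples}

\subsubsection{Vectors}
Let $r=1$ and $Z=ss^*-tt^*$, where $s,t\in\K^n$. Since $\|Z\|_{S_1}\leq2\|Z\|_{(1)}$, inequalities \eqref{eq:nsp1} and \eqref{eq:iso} give
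$$
\tfrac{1}{128}\|Z\|_{S_1}\leq\|Z\|_{\A}\leq\|Z\|_{S_1}.
$$
Computing the two eigenvalues of $Z$ shows that
$$
\|Z\|_{S_1}=\min_{|\omega|=1}\|s-\omega t\|_2\cdot\max_{|\omega|=1}\|s-\omega t\|_2,
$$
where $\omega\in\K$. This proves Corollary~\ref{cor:pr} and its complex version.

The family is also stable with respect to amplitudes. The maximum above is at least $(\|s\|_2+\|t\|_2)/\sqrt2$, so the Cauchy--Schwarz inequality and isotropy yield
$$
\min_{|\omega|=1}\|s-\omega t\|_2\leq182\Big(\frac1N\sum_{k=1}^N\left(|\inr{a_k,s}|-|\inr{a_k,t}|\right)^2\Big)^{1/2}.
$$

\subsubsection{General Matrices}
Let $X\in\K^{n\times n}$ be arbitrary. The Hermitian matrix
$$
\tilde X=\begin{pmatrix}0&X\\X^*&0\end{pmatrix}
$$
has the singular values of $X$, each repeated twice. For $a=(u,v)\in\K^{2n}$ we have $\inr{a,\tilde Xa}=2\,{\rm Re}\inr{u,Xv}$. Theorems~\ref{thm:main} and \ref{thm:noisy}, with parameters $2n$ and $2r$, therefore cover general matrices under bilinear measurements. Rectangular matrices are handled by padding. Applying \eqref{eq:nsp2} to the kernel gives the following.
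\begin{Corollary}
For every $1\leq r\leq n$ there is an explicit subspace of $\R^{n\times n}$, of codimension at most $rn^{1+o(1)}$, on which $\|X\|_{S_2}\leq r^{-1/2}\|X\|_{S_1}$.
\end{Corollary}
The known estimates on the Gelfand widths of the nuclear norm ball \cite{CD,CDK} show that a codimension of order $rn$ is necessary. They attain it by random subspaces.

\section{Noisy Measurements}\label{sec:noise}
The passage from a null space property to a recovery guarantee is standard (see, e.g., \cite{KKRT}). We include it for completeness.

\subsection{Proof of Theorem~\ref{thm:noisy}}
Let $X$ and $\hat X$ be any Hermitian matrices, and put $Z=\hat X-X$. By Mirsky's inequality \cite{Bha},
$$
\|\hat X\|_{S_1}\geq\sum_l|\sigma_l(X)-\sigma_l(Z)|\geq\|X\|_{(r)}-\|Z\|_{(r)}+\tau_r(Z)-\tau_r(X).
$$
After rearranging,
$$
\|Z\|_{S_1}\leq2\|Z\|_{(r)}+2\tau_r(X)+\|\hat X\|_{S_1}-\|X\|_{S_1}.
$$
Combined with \eqref{eq:nsp1}, this gives
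\begin{equation}\label{eq:two}
\|Z\|_{S_1}\leq4\tau_r(X)+128\sqrt r\,\|Z\|_{\A}+2\left(\|\hat X\|_{S_1}-\|X\|_{S_1}\right).
\end{equation}

Now let $\hat X$ be as in the theorem. In either program $X$ is feasible and $N^{-1}\|\A(\hat X)-y\|_1\leq\eta$, so $\|Z\|_{\A}\leq2\eta$. For \eqref{eq:P1} we have $\|\hat X\|_{S_1}\leq\|X\|_{S_1}$. For \eqref{eq:P2} both matrices are positive semidefinite, and by \eqref{eq:iso},
$$
\|\hat X\|_{S_1}-\|X\|_{S_1}=\tr Z\leq2\eta .
$$
In both cases \eqref{eq:two} yields $\|Z\|_{S_1}\leq4\tau_r(X)+260\sqrt r\,\eta$. The bound in the Frobenius norm follows by inserting this estimate and $\|Z\|_{\A}\leq2\eta$ into \eqref{eq:nsp2}.
\endproof

\subsection{Examples}

\subsubsection{PhaseLift}
Let $r=1$ and $X=xx^*$. Given a solution $\hat X$ of \eqref{eq:P2}, let $\hat x\hat x^*$ be the leading term in its spectral decomposition. Then $\|\hat x\hat x^*-\hat X\|_{S_1}\leq\|xx^*-\hat X\|_{S_1}$, and Theorem~\ref{thm:noisy} gives the following.
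\begin{Corollary}
There are $N=n^{1+o(1)}$ explicit isotropic vectors in $\K^n$ for which the following holds. For every $x\in\K^n$ and every $w\in\R^N$, the estimate $\hat x$ obtained from $y_k=|\inr{a_k,x}|^2+w_k$ satisfies
$$
\min_{|\omega|=1}\|\hat x-\omega x\|_2\cdot\max_{|\omega|=1}\|\hat x-\omega x\|_2\leq520\,\frac{\|w\|_1}{N}.
$$
\end{Corollary}
This has the same form as the guarantee of \cite{CL} for Gaussian vectors.

\subsubsection{Quantum States}
By isotropy, the matrices $a_ka_k^*/N$ form a quantum measurement with $N$ outcomes. For a state $X$, that is, a positive semidefinite matrix of trace $1$, the distribution of the outcome is $p_X=\A(X)/N$. All states have the same nuclear norm, so \eqref{eq:two} gives the following.
\begin{Corollary}
There is an explicit measurement on $\C^n$ with at most $rn^{1+o(1)}$ outcomes such that, for every state $X$ of rank at most $r$ and every state $Y$,
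$$
\|p_X-p_Y\|_1\geq\frac{\|X-Y\|_{S_1}}{128\sqrt r}.
$$
\end{Corollary}

\section{Connection with Results on Euclidean Sections}\label{sec:sections}
It is natural to ask whether the factor $n^{o(1)}$ in \eqref{eq:N} can be replaced by a constant. This is at least as hard as a long-standing problem about linear measurements. Freeman and Ghoreishi \cite{FG} showed that stable phase retrieval by frames of bounded norm forces control of an $\ell_1$ norm. In the present setting the connection is direct.
\begin{Proposition}\label{prop:kashin}
Let $(a_k)_{k=1}^N$ be an isotropic family in $\R^n$, and suppose that
$$
\frac1N\sum_{k=1}^N\left|\inr{a_k,s}^2-\inr{a_k,t}^2\right|\geq\kappa\|s-t\|_2\|s+t\|_2
$$
for all $s,t\in\R^n$. Then the vectors $b_k=\|a_k\|_2\,a_k/\sqrt n$ satisfy
$$
\kappa\|u\|_2\leq\frac1N\sum_{k=1}^N|\inr{b_k,u}|\leq\|u\|_2\quad\text{for every }u\in\R^n .
$$
\end{Proposition}
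\proof
By \eqref{eq:product}, $N^{-1}\sum_k|\inr{a_k,u}\inr{a_k,v}|\geq\kappa\|u\|_2$ for every unit vector $v$. The mean of $|\inr{a_k,v}|$ over the unit sphere is at most $\|a_k\|_2/\sqrt n$, which gives the lower bound. The upper bound follows from the Cauchy--Schwarz inequality, because $N^{-1}\sum_k\|a_k\|_2^2=n$.
\endproof

Thus Theorem~\ref{thm:main} with $r=1$ and $N=O(n)$ would give an explicit embedding of $\ell_2^n$ in $\ell_1^{O(n)}$ with bounded distortion. Random embeddings of this kind have been known since the 1970s, but we know of no explicit one. The construction of \cite{GLR} has proportional dimension and distortion $(\log n)^{O(\log\log\log n)}$. That of \cite{Ind} has bounded distortion and dimension $n2^{(\log\log n)^{O(1)}}$. The overhead in \eqref{eq:N} has the same form as the latter. In this sense, explicit recovery from quadratic measurements now costs about as much, in every rank, as the explicit embedding of $\ell_2^n$ in $\ell_1$.

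\end{document}
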